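\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Lat}{Lat}
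\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}

\title{Heegaard Floer homology is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is $\PSPACE$-hard to decide whether a cobordism map on the minus flavor of Heegaard Floer homology vanishes, and to compute the correction term of Ozsv\'ath and Szab\'o. The second statement already holds for the spin structure on the double branched cover of a knot. Hence the concordance invariant of Manolescu and Owens is $\PSPACE$-hard, even to approximate. The main tool extends the lattice model of Heegaard Floer homology from plumbings to surgeries on arbitrary links, up to an error which is polynomial in the size of the link and independent of the framings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To a closed, oriented 3-manifold $Y$ with a $\Spin^c$ structure $\frs$, Ozsv\'ath and Szab\'o \cite{OSDisks} assign a module $\HF^-(Y,\frs)$ over $\F[U]$, where $\F=\Z/2\Z$. To a $\Spin^c$ cobordism $(W,\frt)$ they assign a map $F_{W,\frt}$ \cite{OSTriangles}. Zemke's graph TQFT \cite{ZemGraph} accounts for the basepoints in this construction, and shows in particular that on $\HF^-$ the map $F_{W,\frt}$ depends on no auxiliary path. When $Y$ is a rational homology sphere, the module determines the correction term $d(Y,\frs)$ \cite{OSGraded}, which is the source of many of the 4-dimensional applications of the theory.

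These invariants are defined by counting holomorphic curves, and finding a direct way to calculate them has been a central aim of the subject. Combinatorial descriptions were found for $\widehat{\HF}$ \cite{SarkarWang,LOT}, for link Floer homology \cite{MOS,MOST}, and finally for the whole theory:

\begin{thm}[\cite{MO,MOT}]\label{thm:MOT}
The completed Heegaard Floer modules of closed 3-manifolds, and the mod 2 mixed invariants of closed 4-manifolds, are algorithmically computable.
\end{thm}

The complexes in Theorem~\ref{thm:MOT} are enormous. One might hope that they can be replaced by a formula of the kind available for the classical or quantum invariants, such as a determinant or a state sum. In this paper we show that, under a standard hypothesis from complexity theory, they cannot. On the way we obtain a simple formula which describes $\HF^-$ of an arbitrary link surgery at large scale.

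All coefficients are in $\F$. We place the generator of $\HF^-(S^3)$ in degree $0$, so $d(Y,\frs)$ is the top degree of a non-torsion element of $\HF^-(Y,\frs)$.

\subsection{The complexity of the TQFT}

Recall that $\PSPACE$ is the class of decision problems which can be solved with a polynomial amount of memory. A problem is $\PSPACE$-hard if every problem in this class reduces to it in polynomial time. Our inputs are link diagrams. Framings and Chern classes are written in unary, so no hardness comes from compressing large numbers.

\begin{mainthm}\label{thm:A}
The following problem is $\PSPACE$-hard. Given a Kirby diagram of a 2-handle cobordism $W\colon Y_0\to Y_1$ between rational homology spheres, and $\frt\in\Spin^c(W)$, decide whether
\[
F_{W,\frt}\colon \HF^-(Y_0,\frt|_{Y_0})\to \HF^-(Y_1,\frt|_{Y_1})
\]
is zero.
\end{mainthm}

If $K\subset S^3$ is a knot, its double branched cover $\Sigma(K)$ has a unique spin structure $\frs_0$. Manolescu and Owens \cite{MOwens} showed that
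\[
\delta(K):=2d(\Sigma(K),\frs_0)
\]
is a homomorphism from the concordance group to $\Z$, which equals $-\sigma(K)/2$ for alternating knots.

\begin{mainthm}\label{thm:B}
It is $\PSPACE$-hard to decide, from a diagram of a knot $K$, whether $\delta(K)>0$. For each fixed $\varepsilon>0$, this remains true for diagrams which are promised to satisfy $|\delta(K)|\ge n^{1-\varepsilon}$, where $n$ is the number of crossings.

Likewise, it is $\PSPACE$-hard to decide whether $d(Y,\frs_0)>0$, from a surgery diagram of a $\Z/2\Z$-homology sphere $Y$.
\end{mainthm}

For comparison, the Alexander polynomial and the signature can be computed in polynomial time. The Jones polynomial is $\#\mathsf P$-hard \cite{JVW}. However, it can be computed in polynomial time with an oracle for $\#\mathsf P$, as can any sum of efficiently computable integer weights over states of polynomial size. The inclusions
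\[
\mathsf{NP}\subseteq \mathsf P^{\#\mathsf P}\subseteq\PSPACE
\]
are both expected to be strict; see \cite{AroraBarak} for background. Theorems~\ref{thm:A} and~\ref{thm:B} therefore give the following.

\begin{maincor}\label{cor:C}
Unless $\mathsf P^{\#\mathsf P}=\PSPACE$, neither the correction term nor the vanishing of a cobordism map can be determined in polynomial time from the values of such state sums. Unless $\mathsf{NP}=\PSPACE$, the inequality $\delta(K)>0$ does not admit certificates which can be checked in polynomial time.
\end{maincor}

\subsection{A lattice model for arbitrary surgeries}

Suppose $\Lambda$ is a nondegenerate symmetric integer matrix. The superlevel sets of the quadratic form $z^T\Lambda z$ on a translate of $\Z^\ell$ determine an $\F[U]$-module $\bH(\Lambda,\frs)$; see Section~\ref{sec:lattice}. For plumbing trees, this is N\'emethi's lattice homology \cite{Nemethi}, and Zemke \cite{ZemLattice} proved that it agrees with $\HF^-$.

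For a general link, the linking matrix does not determine the Floer homology of the surgery. We show that it does so up to a bounded error. Define the \emph{size} of a link diagram to be the number of crossings plus the number of components.

\begin{mainthm}\label{thm:D}
There is an integer $c_0\ge 1$ with the following property. Let $L\subset S^3$ be a link with a diagram of size $N$, and set $\nu=c_0N^4$. For every integral framing with nondegenerate linking matrix $\Lambda$, and every $\frs\in \Spin^c(S^3_\Lambda(L))$, there is a homogeneous $\F[U]$-linear map
\[
\HF^-(S^3_\Lambda(L),\frs)\to \bH(\Lambda,\frs)
\]
whose degree has absolute value at most $\nu$, and whose kernel and cokernel are annihilated by $U^\nu$.
\end{mainthm}

The essential point is that $\nu$ does not depend on the framings.

\subsection{Outline of the reduction}

Consider a component of $L$ with large framing $\mp P$. Optimizing over its lattice coordinate contributes a term
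\[
\pm\max_{y}\,(2yu-Py^2)
\]
to the weight function, where $u$ is a linear form which records linking numbers. This term is piecewise linear in $u$, with features at scale $P$. Theorem~\ref{thm:D} lets us choose the linear forms freely, and then take $P$ much larger than the error.

In this way we build a landscape whose peaks encode the satisfying assignments of a Boolean formula. Two peaks are joined by a high pass when the assignments differ in one variable. The landscape rises to infinity in two opposite directions, and the correction term is approximately the greatest height at which one can travel from one of these to the other. It therefore decides whether two given assignments are connected, which is a $\PSPACE$-complete problem \cite{GKMP}.

\subsection{Further commentary}

The proof of Theorem~\ref{thm:D} rests on the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}. The idea of reading this formula as a cubical complex, and comparing it with lattice homology, is due to Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}; see also \cite{GorskyNemethi}. Those works and \cite{ZemLattice} obtain exact results for special links, whereas we give up exactness in order to treat every link. Our elimination of coordinates is in the spirit of the reduction theorem of L\'aszl\'o and N\'emethi \cite{LaszloNemethi}. We are not aware of an earlier hardness theorem for correction terms or for the cobordism maps.

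We prove lower bounds only. We expect that the algorithm of Theorem~\ref{thm:MOT} can be run in polynomial space, but we do not show this. Our examples have large first homology, and their complexity lies in high powers of $U$. The method does not settle the corresponding questions for integer homology spheres, for $\widehat{\HF}$, for the knot invariant $\tau$, or for the invariants of closed 4-manifolds.

\subsection{Outline of the paper}

Section~\ref{sec:lattice} sets up lattice homology. Section~\ref{sec:HF} states the link surgery formula and estimates its summands. Theorem~\ref{thm:D} is proven in Section~\ref{sec:comparison}. In Section~\ref{sec:encoding} we turn a Boolean formula into a matrix, and in Section~\ref{sec:levels} we study its superlevel sets. Section~\ref{sec:hardness} realizes the matrix by a knot and proves Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Lattice preliminaries}\label{sec:lattice}

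Let $\Lambda$ be a nondegenerate symmetric $\ell\times\ell$ integer matrix, and write
\[
g(z):=z^T\Lambda z.
\]
A coset $\cZ\subset\Q^\ell$ of $\Z^\ell$ is \emph{characteristic} if $2(\Lambda z)_i\in \Lambda_{ii}+2\Z$ for all $z\in\cZ$ and all $i$. If $\Lambda$ is the linking matrix of a framed link, then each vector $2\Lambda z$ is the Chern class of a $\Spin^c$ structure on the trace of the surgery. Restriction to the boundary identifies characteristic cosets with $\Spin^c$ structures $\frs$ on the surgered manifold. The coset is self-conjugate if $\cZ=-\cZ$.

Fix $\cZ$. Since $g(z+e_i)-g(z)=2(\Lambda z)_i+\Lambda_{ii}$, the values of $g$ on $\cZ$ lie in a single coset $G$ of $2\Z$. Give $\R^\ell$ the unit cubical decomposition with vertex set $\cZ$. For a cube $Q$ of any dimension, set
\[
w(Q):=\min\{g(z): z\text{ is a vertex of }Q\}.
\]
For $t\in\R$, let $S_t$ be the union of the closed cubes with $w(Q)\ge t$.

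Let $R$ be the graded $\F[U,U^{-1}]$-module with one copy of $\F$ in each degree in $G$, where $U$ has degree $-2$. Give the symbol $Q$ degree $\dim Q$. Let $\Lat(Q)\subset R\cdot Q$ be the $\F[U]$-submodule spanned by the elements of degree at most $w(Q)+\dim Q$.

\begin{define}
If $X\subseteq\R^\ell$ is a cubical subcomplex, we write $\bH(X)$ for the homology of
\[
\prod_{Q\subseteq X}\Lat(Q)
\]
with the cubical differential. We write $\bH(\Lambda,\frs)$, or just $\bH$, for $\bH(\R^\ell)$.
\end{define}

Here and below, products of graded modules are taken one degree at a time. Writing $H^{\lf}_*$ for locally finite homology, we have
\begin{equation}\label{eq:lf}
\bH(X)=\bigoplus_{t\in G}\bigoplus_{q=0}^{\ell} H_q^{\lf}(S_t\cap X).
\end{equation}
The $(t,q)$ summand lies in degree $t+q$, and $U$ acts by the inclusions $S_t\subseteq S_{t-2}$.

\section{Heegaard Floer homology}\label{sec:HF}

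\subsection{The link surgery formula}

Let $L=L_1\cup\dots\cup L_\ell$ be an oriented link in $S^3$. For $E\subseteq\{1,\dots,\ell\}$, write $L_E$ for the corresponding sublink. The link Floer complex of $L_E$ \cite{OSLinks} is a complex computing $\HF^-(S^3)$, with an Alexander filtration $A_i$ for each $i\in E$. We write $A^-(L_E,s)$ for the subcomplex on which $A_i\le s_i$ for all $i\in E$.

This complex is defined over a polynomial ring with several variables $U_i$. They all induce the same map $U$ on homology. Indeed, the relative homology maps of \cite{ZemGraph} are chain homotopies between them. These maps count the same disks as the differential, with weights, and so preserve the subcomplex. At the chain level we let $U$ act as $U_1$.

We use the surgery formula in the following form.

\begin{thm}[\cite{MO}, \cite{ZemSurgery}]\label{thm:surgery}
Let $\Lambda$ be the linking matrix of an integral framing of $L$, and assume that it is nondegenerate. Let $\cZ$ be the coset corresponding to $\frs\in\Spin^c(S^3_\Lambda(L))$. There is a graded chain complex $C=\prod_Q C(Q)$ over $\F[U]$, indexed by the cubes of $\R^\ell$, which satisfies the following:
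\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} Suppose $Q$ has lowest corner $z$, center $z_Q$, and set of directions $E$. Then $C(Q)$ is a model for $A^-(L_E,s)$, where $s_i=(\Lambda z_Q)_i$, with its Maslov grading raised by $g(z)+|E|$.
\item\label{S2} The differential sends $C(Q)$ into the sum of the $C(Q')$ over the faces $Q'\subseteq Q$. Its component to the lower codimension one face in direction $i$ is the inclusion which drops the condition on $A_i$, followed by a homotopy equivalence. Its component to the upper face is defined in the same way, after exchanging the roles of the two basepoints on $L_i$.
\item\label{S3} There is an isomorphism $H_*(C)\to\HF^-(S^3_\Lambda(L),\frs)$ of degree $-(2\ell+3\sigma(\Lambda))/4$.
\item\label{S4} Let $\Pi$ be the affine coordinate subspace through $z\in\cZ$ with set of directions $E$, and suppose $\Lambda|_E$ is nondegenerate. Let $W$ be the 2-handle cobordism from surgery on $L_E$ to surgery on $L$, and let $\frt$ be the restriction to $W$ of the $\Spin^c$ structure with Chern class $2\Lambda z$. Then the inclusion of $\prod_{Q\subseteq\Pi}C(Q)$ into $C$ induces $F_{W,\frt}$ on homology.
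\end{enumerate}
\end{thm}

This is the main theorem of \cite{MO}, together with the descriptions of relative gradings and 2-handle maps given there. For the absolute grading in \ref{S3}, see \cite{ZemSurgery}. To translate from the notation of \cite{MO}, let the multi-grading $\mathbf s$ correspond to the $\ell$-dimensional cube with center $\Lambda^{-1}\mathbf s$. The summand indexed by $\mathbf s$ and a sublink $M$ corresponds to the face of this cube on which the coordinates in $M$ take their lower values.

\subsection{Estimates for a single cube}

Suppose from now on that $L$ has a diagram of size $N$. We write $a_+$ for $\max(a,0)$.

\begin{lem}\label{lem:local}
There is an integer $c=O(N^3)$, with $c\geq \ell$ and depending only on $N$, such that the following hold for every framing and every cube $Q$:
\begin{enumerate}
\item $H_*(C(Q))$ has rank one over $\F[U]$, and its torsion is annihilated by $U^c$.
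\item $H_*(C(Q))$ vanishes in degrees above $w(Q)+c$, and has a non-torsion element of degree at least $w(Q)-c$.
\item The map from $C(Q)$ to each codimension one face is an isomorphism on homology after inverting $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$, $E$ and $s$ be as in \ref{S1}. If $E=\emptyset$, the homology is $\F[U]$, generated in degree $w(Q)$, so assume $E\neq\emptyset$.

The link $L_E$ has a grid diagram of size $O(N)$. By the grading formulas of \cite{MOST}, the Maslov and Alexander gradings on $\widehat{\mathit{HFL}}(L_E)$ are bounded in absolute value by an integer $b=O(N^2)$. After cancellation, the link Floer complex is filtered homotopy equivalent to a complex $D$ which is free over $\F[U_i:i\in E]$ on a homogeneous basis of $\widehat{\mathit{HFL}}(L_E)$. In this model, $A^-(L_E,s)$ is freely generated by the elements
\[
\Big(\prod_{i\in E}U_i^{(A_i(\mathbf x)-s_i)_+}\Big)\cdot \mathbf x,
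\]
as $\mathbf x$ ranges over the basis.

Let $k_i$ be the least exponent of $U_i$ which occurs. All exponents of $U_i$ lie in $[k_i,k_i+2b]$, and $|k_i-(-s_i)_+|\le b$. Setting $D'=\big(\prod U_i^{k_i}\big)D$, we obtain
\begin{equation}\label{eq:sandwich}
\Big(\prod_{i\in E}U_i^{2b}\Big)D'\subseteq A^-(L_E,s)\subseteq D'.
\end{equation}
The homology of $D'$ is $\F[U]$, generated in degree $-2\sum k_i$. Equation~\eqref{eq:sandwich} gives maps in both directions between $H_*(D')$ and $H_*(A^-(L_E,s))$, and both compositions are $U^{2b|E|}$. This proves (1), and gives a non-torsion element in degree $-2\sum k_i-4b|E|$. Moreover, $D'$ vanishes above degree $b-2\sum k_i$.

Thus (2) holds with $w(Q)$ replaced by $g(z)-2\sum_{i\in E}(-s_i)_+$. For $I\subseteq E$, we compute
\[
g\Big(z+\sum_{i\in I}e_i\Big)=g(z)+2\sum_{i\in I}s_i-\sum_{i\in I,\ j\in E\setminus I}\Lambda_{ij}.
\]
The last sum contains no diagonal entries, so it has absolute value at most $N$. Minimizing over $I$, we see that $w(Q)$ is within $N$ of $g(z)-2\sum(-s_i)_+$. This proves (2).

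Finally, the image of each inclusion in \ref{S2} contains a power of $U_i$ times the target, which implies (3).
\end{proof}

\section{Comparison with the lattice}\label{sec:comparison}

For a cubical subcomplex $X\subseteq \R^\ell$, write $C|_X$ for $\prod_{Q\subseteq X}C(Q)$. We prove a version of Theorem~\ref{thm:D} which is natural in $X$.

\begin{prop}\label{prop:comparison}
For each $X$ there is an $\F[U]$-linear map
\[
f_X\colon H_*(C|_X)\to\bH(X)
\]
of degree $-2c$, whose kernel and cokernel are annihilated by $U^{3c(\ell+1)}$. These maps commute with the inclusions of subcomplexes.
\end{prop}

\begin{proof}
Call a map \emph{carried by faces} if it sends the summand of each cube $Q$ into the summands of the faces of $Q$. Such a map is defined on both direct sums and direct products, and restricts to every $X$. We proceed in four steps.

\smallskip
\noindent\emph{Step 1: minimal models.} Each $C(Q)$ is a complex of free graded $\F[U]$-modules which is bounded above in degree. It is therefore homotopy equivalent to a minimal free resolution of its homology. By Lemma~\ref{lem:local}, this resolution vanishes above degree $w(Q)+c$.

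The filtration of $C$ by the dimension of cubes is finite, so the homological perturbation lemma transfers the differential to the product of these resolutions. The new differential, the equivalences and the homotopies are all carried by faces. Hence we may assume that
\begin{equation}\label{eq:top}
C(Q)\text{ vanishes in degrees above }w(Q)+c.
\end{equation}

\smallskip
\noindent\emph{Step 2: an augmentation.} Let $C^{\oplus}=\bigoplus_QC(Q)$, and filter $U^{-1}C^\oplus$ by the dimension of cubes. By Lemma~\ref{lem:local}, each $U^{-1}H_*(C(Q))$ is a graded module of rank one over $\F[U,U^{-1}]$, and the face maps are isomorphisms. Since $\F$ has two elements, there is at most one isomorphism of a given degree between two such modules. Hence the $E^1$ page is the cellular chain complex of $\R^\ell$ with constant coefficients $R$.

It follows that $H_*(U^{-1}C^\oplus)\cong R$, and that the inclusion of $U^{-1}C(z)$ is a quasi-isomorphism for each vertex $z$. Since $\F[U,U^{-1}]$ is a graded field, we can project onto homology. This gives a degree zero chain map
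\[
\epsilon\colon C^\oplus\to R,
\]
whose restriction to each $C(z)$ is a quasi-isomorphism after inverting $U$.

\smallskip
\noindent\emph{Step 3: a diagonal.} Let $I_i$ be the cellular chain complex of the $i$th coordinate line. For a vertex $n$ of this line, let $\pi_{n}$ be the projection of $C^\oplus$ onto the summands whose cubes have lowest corner in the hyperplane $z_i=n$. Set $\pi_{>n}=\sum_{n'>n}\pi_{n'}$. In analogy with the Alexander--Whitney map, define $\Delta_i\colon C^\oplus\to C^\oplus\otimes I_i$ by
\[
\Delta_i(a)=\sum_n\pi_n(a)\otimes\{n\}+\sum_n[\partial,\pi_{>n}](a)\otimes[n,n+1].
\]
This is a chain map, because $[\partial,\pi_{>n}]$ commutes with $\partial$, and $\pi_{>n-1}+\pi_{>n}=\pi_n$.

If $a\in C(Q)$, then $[\partial,\pi_{>n}](a)$ vanishes unless the $i$th factor of $Q$ is $[n,n+1]$. In that case it is the part of $\partial a$ supported in the hyperplane $z_i=n+1$. Apply $\Delta_\ell,\dots,\Delta_1$ in turn to the factor $C^\oplus$, and then apply $\epsilon$. We obtain a degree zero chain map
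\[
\phi\colon C^\oplus\to R\otimes I_1\otimes\dots\otimes I_\ell=\bigoplus_QR\cdot Q,
\]
which is carried by faces.

Consider the component $\phi_Q\colon C(Q)\to R\cdot Q$. To contribute to it, a term must use the commutator in each of the $\dim Q$ directions of $Q$. Each commutator lowers the dimension of the supporting cube, so each must lower it by exactly one. Thus $\phi_Q$ is a composition of codimension one face maps ending at a vertex, followed by $\epsilon$. In particular, $\phi_Q$ is a quasi-isomorphism after inverting $U$.

\smallskip
\noindent\emph{Step 4: the mapping cone.} If $Q'$ is a face of $Q$, then $w(Q')\ge w(Q)$. By Equation~\eqref{eq:top}, the map $U^c\phi$ therefore sends $C(Q)$ into $\bigoplus_{Q'\subseteq Q}\Lat(Q')$. Let $f_X$ be the map which it induces on the homology of the products over $X$.

By Lemma~\ref{lem:local}, the map $H_*(C(Q))\to\Lat(Q)$ induced by $U^c\phi_Q$ has kernel equal to the torsion submodule, which is annihilated by $U^c$. Its image contains a nonzero element of degree at least $w(Q)-3c$. The generator of $\Lat(Q)$ has degree at most $w(Q)+c$, so the cokernel is annihilated by $U^{2c}$. Hence $U^{3c}$ annihilates the homology of the cone of $U^c\phi_Q$.

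The cone of $U^c\phi$ over $X$ has a filtration with $\ell+1$ quotients, each of which is a product of these cones. Its homology is therefore annihilated by $U^{3c(\ell+1)}$, and so are the kernel and cokernel of $f_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Take $X=\R^\ell$ in Proposition~\ref{prop:comparison}, and use \ref{S3}. Since $c=O(N^3)$ and $|\sigma(\Lambda)|\le\ell\le N$, all the bounds are $O(N^4)$. We choose $c_0$ so that $\nu$ dominates each of them, including $3c(\ell+1)$.
\end{proof}

\begin{cor}\label{cor:d}
The direct limit of the groups $H^{\lf}_*(S_t)$, as $t\to-\infty$, is one-dimensional. Let $\mu$ be the largest $t\in G$ for which $H_*^{\lf}(S_t)$ maps onto this limit. Then
\[
|d(S^3_\Lambda(L),\frs)-\mu|\le4\nu.
\]
\end{cor}

\begin{proof}
The module $\HF^-$ of a rational homology sphere has rank one in each $\Spin^c$ structure. By Theorem~\ref{thm:D}, so does $\bH$, and the top degrees of non-torsion elements in the two modules differ by at most $3\nu$. By Equation~\eqref{eq:lf}, the top degree for $\bH$ is $\mu+q$ for some $0\le q\le\ell\le\nu$.
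\end{proof}

\section{Encoding a formula in a matrix}\label{sec:encoding}

\subsection{Connectivity of satisfying assignments}

We view a subset of $\{\pm1\}^k$ as a graph, in which two points are adjacent if they differ in one coordinate. We reduce from the following problem.

\begin{thm}[\cite{GKMP}]\label{thm:GKMP}
Given a 3-CNF formula $\varphi$ in $k$ variables, and satisfying assignments $v_0,v_1\in\{\pm1\}^k$, it is $\PSPACE$-complete to decide whether $v_0$ and $v_1$ lie in the same component of the set of satisfying assignments.
\end{thm}

Fix such an instance. We call it \emph{positive} if the answer is yes, and \emph{negative} otherwise. In order to end up in a spin structure, we first make the problem symmetric.

Set $m=k+6$. For a vector $\xi$ with coordinates $\xi_1,\dots,\xi_m$, write $\lambda(\xi)=\xi_1+\dots+\xi_6$. Let $V\subset\{\pm1\}^6\times\{\pm1\}^k$ consist of the points $\xi=(\beta,v)$ which satisfy one of the following, with the signs in each line chosen to agree:
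\begin{enumerate}
\item $\lambda(\xi)=0$.
\item $\lambda(\xi)=\pm2$ and $\pm v=v_0$.
\item $\lambda(\xi)=\pm4$ and $\pm v$ satisfies $\varphi$.
\item $\lambda(\xi)=\pm6$ and $\pm v=v_1$.
\end{enumerate}
Note that $V=-V$. Let $\xi^\pm$ be the unique point of $V$ with $\lambda=\pm6$, and set
\[
\xi^0=(-1,-1,-1,1,1,1,v_0).
\]

\begin{lem}\label{lem:V}
For a positive instance, $\xi^+$, $\xi^0$ and $\xi^-$ lie in one component of $V$. For a negative instance, they lie in three different components.
\end{lem}

\begin{proof}
For a positive instance, start at $\xi^+$, flip the first coordinate, move $v$ from $v_1$ to $v_0$, and flip the next two coordinates. This reaches $\xi^0$. Then move $v$ freely to $-v_0$, flip the fourth and fifth coordinates, move $v$ to $-v_1$, and flip the sixth. This reaches $\xi^-$.

Conversely, suppose a path from $\xi^+$ reaches $\lambda=2$. Consider its first visit to $\lambda=2$, and its last visit to $\xi^+$ before that. In between we have $\lambda=4$, so $v$ moves from $v_1$ to $v_0$ through satisfying assignments. Hence, for a negative instance, $\lambda\ge4$ on the component of $\xi^+$. By symmetry, $\lambda\le-4$ on the component of $\xi^-$.
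\end{proof}

The complement of $V$ is a union of polynomially many faces of $\{\pm1\}^m$. Each is obtained by fixing $\beta$, and either fixing one wrong coordinate of $v$ or violating one clause. Such a face has the form $\{\langle a,\xi\rangle=r(a)\}$, where $a\in\{0,\pm1\}^m$ has $r(a)\ge7$ nonzero entries. Let $\cA$ be the set of these vectors. Since $V=-V$, we have
\begin{equation}\label{eq:V}
V=\{\xi\in\{\pm1\}^m: |\langle a,\xi\rangle|\le r(a)-2\text{ for all }a\in\cA\}.
\end{equation}

\subsection{The matrix}

Let $p$ be a large odd integer. Our lattice has coordinates $x=(x_0,\dots,x_m)$, and further coordinates $y_j$ which we call \emph{legs}. We define $\Lambda$ by its quadratic form,
\begin{equation}\label{eq:g}
g(x,y)=-x_0^2+\sum_j\eta_j\big(2y_ju_j(x)-P_jy_j^2\big),
\end{equation}
where the legs are as follows:
\[
\begin{array}{l|l|l|l|c}
\text{type}&\text{number}&u_j(x)&P_j&\eta_j\\ \hline
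\text{wedge}&\text{one for each }1\le i\le m&2x_i&p&+1\\
\text{wall}&\text{seven for each }1\le i\le m&x_i&p&-1\\
\text{clause}&\text{one for each }a\in\cA&x_0+2\langle a,x\rangle&2(r(a)-2)p+1&-1\\
\text{exit}&M&x_0+2\lambda(x)&12p+1&+1
\end{array}
\]
Here $\langle a,x\rangle$ and $\lambda(x)$ involve only $x_1,\dots,x_m$. We call the legs with $\eta_j=+1$ \emph{rewards}, and those with $\eta_j=-1$ \emph{penalties}. There are $n_+=7m+|\cA|$ penalties. We choose $M\in\{104n_+,104n_++1\}$ so that $M+|\cA|$ is even. We write $u_\ex$ for the linear form shared by the exit legs.

Let $\cZ$ be the coset on which all the $x_i$ and all the wedge legs lie in $\Z+\tfrac12$, and the other legs lie in $\Z$. We refer to the points $x\in(\Z+\frac12)^{m+1}$ as \emph{sites}.

\begin{lem}\label{lem:parity}
The determinant of $\Lambda$ is odd, and $\cZ$ is the unique self-conjugate characteristic coset. The graph which records the odd off-diagonal entries of $\Lambda$ is a disjoint union of stars and isolated vertices.
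\end{lem}

\begin{proof}
In this graph, $x_i$ is joined to its seven walls for $i\ge 1$, the vertex $x_0$ is joined to the clause and exit legs, and the wedges are isolated. Every leg has odd diagonal entry. Eliminating the legs modulo 2 leaves the diagonal matrix with entries $1+|\cA|+M$ and $7,\dots,7$, all of which are odd. Hence $\det\Lambda$ is odd.

For $z\in\cZ$, the vector $2z$ is odd exactly on the $x_i$ and the wedges. One reads off from the table that $(\Lambda\cdot2z)_i\equiv\Lambda_{ii}\pmod 2$ in every row. Clearly $\cZ=-\cZ$, and uniqueness follows since the determinant is odd.
\end{proof}

Write $\|u_j\|$ for the sum of the absolute values of the coefficients of $u_j$, and set
\[
\kappa=2\sum_j\|u_j\|.
\]
Neither $\kappa$ nor the off-diagonal part of $\Lambda$ depends on $p$. We assume from now on that $p\ge1000\kappa$.

\section{The superlevel sets}\label{sec:levels}

\subsection{Eliminating the legs}

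Define
\[
T_j(u)=\max_y\,(2yu-P_jy^2),
\]
where $y$ ranges over $\Z+\frac12$ for a wedge, and over $\Z$ otherwise. The maximum is attained at an allowed value nearest to $u/P_j$. For each site $x$, choose a maximizer $\hat y_j(x)$ for $u=u_j(x)$, and set
\[
e_j(x,y)=T_j(u_j(x))-\big(2yu_j(x)-P_jy^2\big)\ge0.
\]
On $\cZ$, Equation~\eqref{eq:g} becomes
\begin{equation}\label{eq:gh}
g(x,y)=h(x)-\sum_j\eta_je_j(x,y_j),\qquad\text{where}\quad h(x):=-x_0^2+\sum_j\eta_jT_j(u_j(x)).
\end{equation}

\begin{lem}\label{lem:round}
If the sites $x$ and $x'$ are vertices of a common unit cube, then
\[
|\hat y_j(x)-\hat y_j(x')|\le1\qquad\text{and}\qquad e_j(x,\hat y_j(x'))\le2\|u_j\|.
\]
\end{lem}

\begin{proof}
The first inequality holds because $|u_j(x)-u_j(x')|\le\|u_j\|<P_j$. The second follows from the identity
\[
e_j(x,\hat y_j(x'))+e_j(x',\hat y_j(x))=2\big(\hat y_j(x)-\hat y_j(x')\big)\big(u_j(x)-u_j(x')\big).\qedhere
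\]
\end{proof}

We record two elementary estimates. For a leg which is not a wedge, $T_j(u)=0$ when $|u|\le P_j/2$. If $|u|=P_j/2+v$ with $v\ge0$, then
\begin{equation}\label{eq:T}
\max\big(2v,\ v+v^2/P_j\big)\le T_j(u)\le2\big(v+v^2/P_j\big).
\end{equation}
Indeed, taking $y=\pm1$ gives the value $2v$, which is the maximum when $v\le P_j$. In all cases $T_j(u)$ lies between $u^2/P_j-P_j/4$ and $u^2/P_j$.

Next, the wedge and the seven walls of $x_i$ together contribute an even function $\theta(x_i)$ to $h$. On $[0,p/2]$ it equals $2x_i-p/4$. Its slope rises by $4$ at each positive multiple of $p/2$, and in addition falls by $14$ at each odd multiple. The slope is therefore at most $-2$ beyond $p/2$, and we obtain
\begin{equation}\label{eq:theta}
\theta(x_i)\le\tfrac34p-\big|2|x_i|-p\big|,\quad\text{with equality if }|x_i|\le p/2.
\end{equation}

Set
\[
H=\tfrac34mp\qquad\text{and}\qquad D(x)=\sum_{i=1}^m\big|2|x_i|-p\big|.
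\]
Index the clause legs by $\cA$, and write $T_\ex$ for the function associated to an exit leg. Then
\begin{equation}\label{eq:h}
h(x)\le H-x_0^2-D(x)-\sum_{a\in\cA}T_a(u_a(x))+M\,T_\ex(u_\ex(x)),
\end{equation}
with equality if $|x_i|\le p/2$ for $1\le i\le m$.

For $\xi\in\{\pm1\}^m$, write $x(\xi)$ for the site $(\frac12,\frac p2\xi)$. For a site $x$, write $\sgn(x)\in\{\pm1\}^m$ for the vector of signs of $x_1,\dots,x_m$.

\begin{lem}\label{lem:h}
The function $h$ satisfies the following:
\begin{enumerate}
\item If $\xi\in V$, then $h(x(\xi))=H-\frac14$. If $\xi$ and $\xi'$ are adjacent in $V$, then $h\ge H-p$ at every site on the segment from $x(\xi)$ to $x(\xi')$.
\item For every integer $\rho\ge0$, we have $h(x(\xi^\pm)\pm\rho e_1)\ge H-\frac14$, where $e_1$ is the unit vector in the $x_1$ direction.
\item Suppose $x$ is a site with $|u_\ex(x)|\le6p$ and $h(x)\ge H-\frac43p$. Then $\sgn(x)\in V$, and
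\[
|p\,\lambda(\sgn x)-u_\ex(x)|\le\tfrac43p+2\sqrt p.
\]
\end{enumerate}
\end{lem}

\begin{proof}
At the sites in (1), we have $|u_j|\le P_j/2$ for every leg other than the wedges, by Equation~\eqref{eq:V} and convexity. Hence $h=H-\frac14-D$. Since $D=0$ at $x(\xi)$, and $D\le p-1$ at the sites of the segment, (1) follows.

For (2), assume $\rho\ge1$. The wedge terms do not decrease along the ray. Each penalty has $|u_j|\le P_j/2+2\rho$ and $P_j\ge p$, so it costs at most $8(\rho+\rho^2/p)$ by Equation~\eqref{eq:T}. Each exit leg has $|u_\ex|\ge P_j/2+\rho$ and $P_j\le 13p$, so it gains at least $(\rho+\rho^2/p)/13$. The claim follows since $M\ge104n_+$.

For (3), the last term of Equation~\eqref{eq:h} vanishes, so
\begin{equation}\label{eq:budget}
x_0^2+D(x)+\sum_{a\in\cA}T_a(u_a(x))\le\tfrac43p.
\end{equation}
In particular, $|x_0|\le2\sqrt p$ and $D(x)\le\frac43p$. Since $D(x)=\sum_i|2x_i-p\sgn(x)_i|$, the stated inequality follows.

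Suppose that $\sgn(x)\notin V$. Then $|\langle a,\sgn x\rangle|=r(a)$ for some $a\in\cA$, and so
\[
|u_a(x)|-P_a/2\ge2p-\tfrac12-D(x)-|x_0|.
\]
By Equation~\eqref{eq:T},
\[
D(x)+T_a(u_a(x))\ge4p-1-D(x)-2|x_0|\ge\tfrac83p-1-4\sqrt p.
\]
This contradicts Equation~\eqref{eq:budget}.
\end{proof}

\subsection{Cycles and a degree map}

Let $\gamma$ be an edge path of sites. We lift it to an edge path $\tilde\gamma$ in the lattice of the $x$ coordinates and the rewards, as follows. Over a site $x$, the rewards take the values $\hat y_j(x)$. To follow an edge from $x$ to $x'$, first move $x$, and then change the rewards to $\hat y_j(x')$ one at a time.

Let $Z(\gamma)=\tilde\gamma\times\R^{n_+}$, where the second factor consists of the penalty coordinates. If $\gamma$ is proper, this is a locally finite cubical chain of dimension $n_++1$. By Equation~\eqref{eq:gh} and Lemma~\ref{lem:round},
\begin{equation}\label{eq:Z}
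\text{if }h\ge t\text{ on }\gamma,\text{ then }Z(\gamma)\text{ is supported in }S_{t-\kappa}.
\end{equation}

Extend each $\hat y_j$ to a continuous function on $\R^{m+1}$ by multilinear interpolation on cubes. Define
\[
\Psi=(u_\ex,\Psi_+)\colon\R^\ell\to\R\times\R^{n_+},\qquad\Psi_+(x,y)=\big(y_j-\hat y_j(x)\big)_{j\text{ a penalty}}.
\]

\begin{lem}\label{lem:degree}
The restriction of $\Psi$ to each $S_t$ is proper. A class in $H_*^{\lf}(S_t)$ has nonzero image in the direct limit of Corollary~\ref{cor:d} if and only if its image in $H_*^{\lf}(\R^{n_++1})\cong\F$ is nonzero.
\end{lem}

\begin{proof}
Consider the vertices $(x,y)$ of those cubes of $S_t$ which meet the preimage of a fixed bounded set. At these vertices $u_\ex(x)$ is bounded. For each penalty, $y_j-\hat y_j(x)$ is bounded, and hence so is $e_j(x,y_j)$. Since $g\ge t$, Equations~\eqref{eq:gh} and~\eqref{eq:h} then bound $x_0^2+D(x)$, and also bound $e_j(x,y_j)$ for each reward. There are thus only finitely many such vertices, so $\Psi|_{S_t}$ is proper.

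Now join $x(\xi^-)$ to $x(\xi^+)$ by any edge path, and add the two rays of Lemma~\ref{lem:h}(2). This gives a proper, bi-infinite path $\gamma$ on which $h$ is bounded below. By Equation~\eqref{eq:Z}, $Z(\gamma)$ is a cycle in some $S_t$.

The function $u_\ex$ tends to $-\infty$ and $+\infty$ at the two ends of $\gamma$, and $\Psi_+$ is a translation on each fiber $\R^{n_+}$. Hence $\Psi_*[Z(\gamma)]\ne0$. So $\Psi_*$ is nonzero on the direct limit. As the limit is one-dimensional, $\Psi_*$ is injective on it.
\end{proof}

\subsection{Positive and negative instances}

Set
\[
t_+=H-p-\kappa\qquad\text{and}\qquad t_-=H-\tfrac43p+\kappa,
\]
and consider the compact set
\[
B=S_{t_-}\cap\Psi_+^{-1}(0)\cap\{|u_\ex|\le\tfrac{11}2p\}.
\]

\begin{lem}\label{lem:B}
There is a locally constant map $\chi\colon B\to\pi_0(V)$ which satisfies the following:
\begin{enumerate}
\item If $(x,y)\in B$ and $x$ is a site, then $\chi(x,y)$ is the component of $\sgn(x)$.
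\item At points of $B$ where $u_\ex=\pm\frac{11}2p$, the value of $\chi$ is the component of $\xi^\pm$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(x,y)\in B$, and let $Q=Q_x\times Q_y$ be the smallest cube which contains it. Then $g\ge t_-$ at every vertex of $Q$.

Let $j$ be a penalty. By Lemma~\ref{lem:round}, the values of $\hat y_j$ at the vertices of $Q_x$ consist of one integer or two consecutive integers. The coordinate $y_j=\hat y_j(x)$ lies in their convex hull. Hence the $j$th coordinate of each vertex of $Q_y$ is one of these values. Equation~\eqref{eq:gh} and Lemma~\ref{lem:round} now give
\[
h(x')\ge t_--\kappa=H-\tfrac43p
\]
for every vertex $x'$ of $Q_x$. Also $|u_\ex(x')-u_\ex(x)|\le13$, so Lemma~\ref{lem:h}(3) applies to each $x'$.

The sign vectors of these vertices form a face of $\{\pm1\}^m$, which is therefore contained in $V$. We define $\chi(x,y)$ to be the component containing this face. For any point of $B$ close to $(x,y)$, the corresponding cube has $Q$ as a face. Hence $\chi$ is locally constant. Claim (1) holds by construction.

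If $u_\ex(x)=\frac{11}2p$, then
\[
p\,\lambda(\sgn x')\ge\tfrac{11}2p-13-\tfrac43p-2\sqrt p>4p,
\]
so $\sgn(x')=\xi^+$. The other sign is similar.
\end{proof}

\begin{prop}\label{prop:mu}
For a positive instance, $\mu\ge t_+$. For a negative instance, $\mu<t_-$.
\end{prop}

\begin{proof}
For a positive instance, we can take the path $\gamma$ in the proof of Lemma~\ref{lem:degree} to follow edges of $V$ from $\xi^-$ to $\xi^+$. By Lemma~\ref{lem:h} and Equation~\eqref{eq:Z}, the cycle $Z(\gamma)$ lies in $S_{t_+}$. Hence $\mu\ge t_+$.

Suppose that the instance is negative. Define a function $u'$ on $B$ to be $\frac{11}2p$ where $\chi$ is the component of $\xi^+$, and $-\frac{11}2p$ elsewhere. By Lemmas~\ref{lem:V} and~\ref{lem:B}, it is continuous and agrees with $u_\ex$ where $|u_\ex|=\frac{11}2p$. By the Tietze theorem, it extends to a continuous function $u'$ on $S_{t_-}$ which equals $u_\ex$ where $|u_\ex|\ge\frac{11}2p$, and is bounded elsewhere.

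The map $(u',\Psi_+)$ is at bounded distance from $\Psi$ on $S_{t_-}$, so the two are properly homotopic. By construction, $(u',\Psi_+)$ misses the origin. It therefore induces the zero map to $H_*^{\lf}(\R^{n_++1})$. By Lemma~\ref{lem:degree}, $\mu<t_-$.
\end{proof}

For the cobordism maps, we need one more computation. Let $\Pi$ be the affine coordinate subspace on which $x=x(\xi^0)$, each reward equals $\hat y_j(x(\xi^0))$, and the penalties are free.

\begin{prop}\label{prop:Pi}
Let $\iota\colon\bH(\Pi)\to\bH$ be the map induced by inclusion, and let $i\ge 0$ be an integer.
\begin{enumerate}
\item For a positive instance, $U^i\iota=0$ if $H-\frac14-2i\le t_+$.
\item For a negative instance, $U^i\iota\neq0$ if $H-\frac14-2i\ge t_-$.
\end{enumerate}
\end{prop}

\begin{proof}
On the vertices of $\Pi$ we have
\[
g=H-\tfrac14+\sum_{j\text{ a penalty}}(P_jy_j^2-2y_ju_j),
\]
with $|u_j|\le P_j/2$. Each summand vanishes at $0$, and does not decrease as the integer $y_j$ moves away from $0$.

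If $t\le H-\frac14$, then $S_t\cap\Pi=\Pi$. Otherwise, $S_t\cap\Pi$ misses the origin of $\Pi$ and is preserved by dilations with factor at least $1$. Dilating to infinity then shows that its locally finite homology vanishes. Thus $\bH(\Pi)\cong\F[U]$, generated by the fundamental class $[\Pi]$ at level $H-\frac14$. So $U^i\iota=0$ if and only if $[\Pi]=0$ in $H_*^{\lf}(S_{H-1/4-2i})$.

For a positive instance, let $\gamma$ follow edges of $V$ from $\xi^0$ to $\xi^+$, and then follow the ray of Lemma~\ref{lem:h}(2). The chain $Z(\gamma)$ lies in $S_{t_+}$ and has boundary $\Pi$. This proves (1).

For a negative instance, let $B_0\subseteq B$ be the preimage under $\chi$ of the component of $\xi^0$. By Lemmas~\ref{lem:V} and~\ref{lem:B}, it is disjoint from $\{|u_\ex|=\frac{11}2p\}$. It is therefore a compact and open subset of $S_{t_-}\cap\Psi_+^{-1}(0)$. Restricting to a neighborhood of $B_0$ and applying $\Psi_+$ gives a local degree map
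\[
H^{\lf}_{n_+}(S_{t_-})\to H_{n_+}(S_{t_-},S_{t_-}\setminus B_0)\to H_{n_+}(\R^{n_+},\R^{n_+}\setminus \{0\})\cong\F.
\]
The restriction of $\Psi_+$ to $\Pi$ is a translation, whose unique zero lies in $B_0$. Hence $[\Pi]$ has local degree $1$. It is thus nonzero in $S_{t_-}$, and also in every smaller superlevel set which contains $\Pi$. This proves (2).
\end{proof}

\section{Proofs of the hardness theorems}\label{sec:hardness}

In this section, a quantity is \emph{polynomial} if it is bounded by a polynomial in the length of the instance fixed in Section~\ref{sec:encoding}, independently of $p$.

\subsection{Realizing the matrix}

\begin{lem}\label{lem:knot}
One can construct in polynomial time a diagram of a link $L$, independent of $p$, whose linking numbers are the off-diagonal entries of $\Lambda$. Furthermore, $S^3_\Lambda(L)=\Sigma(K)$ for a knot $K$ with an explicit diagram, whose number of crossings is at most $p$ times a polynomial.
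\end{lem}

\begin{proof}
A star is the intersection graph of one chord crossed by several parallel chords. By Lemma~\ref{lem:parity}, we can therefore draw $\ell$ oriented arcs $\alpha_i$ in the upper half-plane, with endpoints on the horizontal axis, such that $\alpha_i$ and $\alpha_j$ cross once if $\Lambda_{ij}$ is odd and are disjoint otherwise. Choose the crossings arbitrarily.

We can change the signed count of crossings between $\alpha_i$ and $\alpha_j$ by $\pm2$ as follows. Push a finger of $\alpha_i$ horizontally near the axis, over the intervening strands, and clasp it with $\alpha_j$. This adds $O(\ell)$ crossings and changes no other signed count. After polynomially many clasps, the signed count is $\Lambda_{ij}$ for all $i\neq j$.

Let $L_i$ be the union of $\alpha_i$ with its image under the rotation of $\R^3$ by $\pi$ about the axis. Each crossing is duplicated with the same sign, so $\mathrm{lk}(L_i,L_j)=\Lambda_{ij}$.

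The link $L$ is strongly invertible. By the Montesinos trick \cite{Montesinos} (see also \cite{AkbulutKirby}), $S^3_\Lambda(L)$ is the double cover of $S^3$ branched along the boundary $K$ of a disk with bands attached along the $\alpha_i$. The number of half twists in the $i$th band differs from $|\Lambda_{ii}|$ by at most a polynomial. Since $\det\Lambda$ is odd, $K$ has one component. Replacing $K$ by its mirror if necessary, we may assume that the orientations agree.
\end{proof}

Let $N$ be the size of the diagram of $L$, and let $\nu=c_0N^4$. Both are polynomial. We now fix an odd integer
\begin{equation}\label{eq:p}
p\ge1000(\kappa+\nu),
\end{equation}
also of polynomial size. Every diagram below can then be constructed in polynomial time, with its framings written in unary.

\subsection{Cobordism maps}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $Y_0$ be surgery on the sublink of $L$ formed by the penalties, and let $Y_1=S^3_\Lambda(L)$. Both are rational homology spheres. Let $(W,\frt)$ be the cobordism from $Y_0$ to $Y_1$ which \ref{S4} associates to the subspace $\Pi$ of Proposition~\ref{prop:Pi}.

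By Proposition~\ref{prop:comparison},
\[
f_{\R^\ell}\circ F_{W,\frt}=\iota\circ f_\Pi,
\]
and $U^\nu$ annihilates the kernel of $f_{\R^\ell}$ and the cokernel of $f_\Pi$. Hence, for $i\ge\nu$,
\[
U^{i-\nu}\iota=0\quad\Longrightarrow\quad U^iF_{W,\frt}=0\quad\Longrightarrow\quad U^{i+\nu}\iota=0.
\]
Take $i=\lfloor7p/12\rfloor$. Equation~\eqref{eq:p} gives
\[
H-\tfrac14-2(i-\nu)\le t_+\qquad\text{and}\qquad H-\tfrac14-2(i+\nu)\ge t_-.
\]
By Proposition~\ref{prop:Pi}, $U^iF_{W,\frt}=0$ if and only if the instance is positive.

Finally, blow up $W$ at $i$ points, by adding $i$ split unknots with framing $-1$. Extend $\frt$ so that its Chern class evaluates to $3$ on each exceptional sphere. By the blow-up formula \cite{OSTriangles}, each such blow-up multiplies the cobordism map by $U$. The resulting map therefore vanishes exactly for positive instances, and the claim follows from Theorem~\ref{thm:GKMP}.
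\end{proof}

\subsection{Correction terms}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $K$ be the knot of Lemma~\ref{lem:knot}. By Lemma~\ref{lem:parity}, the coset $\cZ$ corresponds to the spin structure on $\Sigma(K)$. Corollary~\ref{cor:d} and Proposition~\ref{prop:mu} give
\begin{align*}
\delta(K)&\ge2H-2p-2\kappa-8\nu&&\text{for a positive instance,}\\
\delta(K)&\le2H-\tfrac83p+2\kappa+8\nu&&\text{for a negative instance.}
\end{align*}
One of the two trefoils has $\delta=-1$. Let $K'$ be the connected sum of $K$ with $\lfloor2H-\frac73p\rfloor$ copies of that trefoil. By additivity of $\delta$ and Equation~\eqref{eq:p}, we have $\delta(K')\ge p/4$ for a positive instance, and $\delta(K')\le-p/4$ for a negative instance. Theorem~\ref{thm:GKMP} now proves the first claim.

The diagram of $K'$ has $n\le p\,n_0$ crossings, where $n_0$ is polynomial. Given $\varepsilon\in(0,1)$, we may require in addition that $p\ge(4n_0)^{1/\varepsilon}$, and $p$ remains of polynomial size. Then $|\delta(K')|\ge p/4\ge n^{1-\varepsilon}$, which proves the second claim.

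For the last claim, note that $\Sigma(K')$ is a $\Z/2\Z$-homology sphere. A surgery diagram for it is obtained from $(L,\Lambda)$ by adding one split unknot, with framing $\pm3$, for each trefoil.
\end{proof}

\end{document}
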